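\documentclass[12pt]{amsart}
\usepackage[letterpaper,centering,text={6.5in,9in}]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[Cyclic capacities and non-recurrence]{Cyclic Gutt--Hutchings capacities and non-recurrence of Hamiltonian diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

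\begin{abstract}
We attach a sequence of capacities of Gutt--Hutchings type to each prime iterate of a Hamiltonian diffeomorphism of a closed symplectically aspherical manifold $(M,\omega)$, and we compare them with ordinary spectral invariants. As an application, we prove that the iterates of a nontrivial Hamiltonian diffeomorphism stay away from the identity, both in Hofer's metric and in the $C^0$-topology, provided that $c_1(TM)$ is a nonpositive multiple of $[\omega]$ or that $M$ is symplectically hyperbolic. This answers a question of Polterovich for these manifolds, and in particular for tori, in all dimensions. For autonomous flows we answer it on every closed symplectically aspherical manifold.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Gutt and Hutchings \cite{gh} used the rotation of loops to refine the symplectic homology capacity to a nondecreasing sequence of capacities. Ahn \cite{ahn} carried their construction over to domains in a closed symplectically aspherical manifold. He compared the first equivariant capacity with the nonequivariant one through the Gysin sequence, and he related the latter to displaceability and heaviness. This leaves open which rigidity phenomena on a closed manifold are seen by the \emph{higher} equivariant capacities. We study their analogues for Hamiltonian diffeomorphisms, where only a cyclic group of rotations survives, and we find that they obstruct recurrence.

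Polterovich \cite{pol} proved that the Hamiltonian group of a closed symplectically aspherical manifold has no torsion. A question of his from 2002 (see \cite{als}) asks for the stable version of this statement: \emph{are the positive iterates of a Hamiltonian diffeomorphism $\phi\neq\id$ of such a manifold separated from the identity in Hofer's metric?} For the parallel questions about the spectral norm and the $C^0$-topology, see Ginzburg and G\"urel \cite{gg}. Rotations of $S^2$ show that some assumption on the manifold is necessary. The strongest results that we know of are the following.

\begin{theorem}[Alizadeh and Shelukhin \cite{als}]
The answer is positive for all Hamiltonian diffeomorphisms of closed surfaces of positive genus, and for autonomous Hamiltonian flows on closed symplectically hyperbolic manifolds.
\end{theorem}

\subsection{Results}
Throughout, $(M,\omega)$ is closed and connected, has dimension $2n$, and is \textbf{symplectically aspherical}: both $[\omega]$ and $c_1=c_1(TM)$ vanish on $\pi_2(M)$. We write $\|\phi\|$ for the Hofer norm of $\phi\in\Ham(M,\omega)$. The spectral norms over $\QQ$ and over $\FF_p$ are denoted by $\gamma_\QQ$ and $\gamma_p$. Put
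\[
\gamma_*(\phi)=\sup_{p\text{ an odd prime}}\gamma_p(\phi)\ \leq\ \|\phi\|.
\]

\begin{definition}
A class in $H^2(M;\RR)$ is \textbf{hyperbolic} if a $2$-form representing it has a bounded primitive on the universal cover. We say that $M$ is of \textbf{nonpositive type} if $\alpha[\omega]+\beta c_1$ is hyperbolic for some $\alpha,\beta\geq0$, not both zero.
\end{definition}

\begin{example}
A symplectically aspherical manifold is of nonpositive type in each of the following cases.
\begin{itemize}
\item $c_1=-\kappa[\omega]$ in $H^2(M;\RR)$ with $\kappa\geq0$. This includes $T^{2n}$ with any linear symplectic form.
\item $[\omega]$ is hyperbolic, that is, $M$ is symplectically hyperbolic. This holds when $M$ has a negatively curved metric \cite{gr}.
\item $c_1$ is hyperbolic. This includes all products of surfaces of positive genus.
\end{itemize}
\end{example}

\begin{theorem}[\S\ref{nearby}]\label{main}
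If $M$ is of nonpositive type, then every $\phi\in\Ham(M,\omega)$ satisfies
\[
\liminf_{k\to\infty}\|\phi^k\|\ \geq\ \liminf_{k\to\infty}\gamma_*(\phi^k)\ \geq\ \frac1{4n}\,\sup_{a\geq1}\gamma_\QQ(\phi^a).
\]
\end{theorem}

No assumption is made on the periodic points of $\phi$. The inequality says more than non-recurrence: one iterate with large spectral norm forces all sufficiently high iterates to be far from the identity.

\begin{corollary}\label{maincor}
If $M$ is of nonpositive type and $\phi\in\Ham(M,\omega)$ is not the identity, then
\[
\inf_{k\geq1}\|\phi^k\|>0\qquad\text{and}\qquad\inf_{k\geq1}d_{C^0}(\phi^k,\id)>0.
\]
\end{corollary}

\begin{proof}
Since $\gamma_\QQ(\phi)>0$, Theorem \ref{main} gives $\liminf\gamma_*(\phi^k)>0$. In particular $\phi^k\neq\id$ for all $k\geq1$. Now use $\gamma_*\leq\|\cdot\|$ and the $C^0$-continuity of $\gamma_*$ at the identity, recalled in Theorem \ref{known}(d).
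\end{proof}

For flows, no condition on the type is needed.

\begin{theorem}[\S\ref{flowsec}]\label{flows}
Let $\phi^t$ be the flow of an autonomous Hamiltonian on any closed symplectically aspherical manifold. Then
\[
\liminf_{t\to\infty}\gamma_*(\phi^t)\ \geq\ \frac1{4n}\,\sup_{s>0}\gamma_\QQ(\phi^s).
\]
Hence, if the flow is nontrivial, the maps $\phi^t$ with $t\geq1$ are separated from the identity in Hofer's metric and in the $C^0$-topology.
\end{theorem}

In the remaining cases we can at least restrict the possible times of recurrence.

\begin{theorem}[\S\ref{gensec}]\label{divis}
Let $\phi\neq\id$ be a Hamiltonian diffeomorphism of any closed symplectically aspherical manifold. If $k_i\to\infty$ and $\gamma_*(\phi^{k_i})\to0$, then there are infinitely many primes each of which divides all but finitely many of the $k_i$.
\end{theorem}

\begin{remark}
We do not settle Polterovich's question for non-autonomous maps on manifolds that are not of nonpositive type. Moreover, the coefficient field in our proofs depends on the iterate, so they do not give non-recurrence for the spectral norm over one fixed field.
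\end{remark}

\subsection{Cyclic capacities}
Let $H$ be a Hamiltonian generating $\phi$, with all iterates nondegenerate. Let $H^m$ be its $m$-th iterate, and let $c(H^m)$ be the spectral invariant of the fundamental class over $\FF_p$, where $p$ is an odd prime. From the $\ZZ/p$-equivariant Floer complex of $H^p$ we extract numbers
\[
c(H^p)=c_0(H;p)\leq c_1(H;p)\leq c_2(H;p)\leq\cdots,
\]
which we call the \textbf{cyclic capacities}. They compare with nonequivariant invariants in three ways.

\begin{theorem}\label{capthm}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item (Proposition \ref{step}) The difference $c_{j+1}(H;p)-c_j(H;p)$ is at most the extra action needed to fill the Floer boundaries of $H^p$ of degree $j$ and level at most $c_j(H;p)$.
\item (Proposition \ref{lower}) $c_{2n(p-1)}(H;p)\geq p\,c(H)$.
\item (Proposition \ref{upper}) For each integer $b\geq1$ there is a constant $C_b$, depending only on $b$, such that for $j\leq p-3$
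\[
c_j(H;p)\leq\frac pb\,c(H^b)+C_b\,(j+1)\max|H|.
\]
\end{enumerate}
\end{theorem}

Theorem \ref{main} follows by moving from an arbitrary iterate to a nearby prime. Suppose that $\gamma_*(\phi^k)\leq\epsilon$, and let $p=k+r$ be the next prime, so that $r=o(p)$. The filtered Floer homology of $\phi^p$ is $\epsilon$-close to that of $\phi^r$. On a manifold of nonpositive type, $\phi^r$ has no orbit whose action and degree are both much larger than $r$. By (a), the cyclic capacities therefore grow by at most $\epsilon$ per step, after an initial range of $O(r)$ steps. By (c), they gain little in that initial range. By (b), they reach $p\,c(H)$ within $2np$ steps. So $\epsilon$ cannot be small.

Part (a) is a quantitative form of the Gysin argument in \cite{ahn}. Part (b) rests on the equivariant pair of pants of Seidel \cite{sei} and of Shelukhin and Zhao \cite{sz}; the coproduct and the Euler class that we use appear in \cite{sz}. Such power operations were applied to pseudo-rotations in \cite{cgg,sh1}, and to finite and $p$-adic group actions in \cite{ats,sh2}. The last two papers, which exploit large prime iterates, are the closest in method to this one. What we add is the passage to a nearby prime and the estimate (c), which is what allows us to treat tori. The proof of (c) borrows the Voronoi tilings of mean dimension theory \cite{glt}.

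\subsection{Organization of the paper}
Section 2 fixes conventions and collects the known results that we use. Section 3 sets up the equivariant Floer complex. In Section 4 we define the cyclic capacities and prove Theorem \ref{capthm}. Section 5 contains the proofs of Theorems \ref{main}, \ref{flows} and \ref{divis}.

\section{Preliminaries}

\subsection{Conventions}
We use homological conventions.
\begin{itemize}
\item (Hamiltonians) A Hamiltonian is a smooth function $H:\RR/\ZZ\times M\to\RR$ which vanishes when $t$ is within $1/4$ of an integer. Every Hamiltonian path can be reparametrized to have this form. We put $|H|=\max|H|$ and $\bar H_t=-H_{-t}$, and we write $H^m$ for $H$ regarded as a function on $\RR/m\ZZ\times M$. If $H$ generates $\phi$, then $H^m$ generates $\phi^m$ and $\bar H$ generates $\phi^{-1}$.
\item (Nondegeneracy) We call $H$ \textbf{strongly nondegenerate} if all $H^m$ are nondegenerate. Such Hamiltonians are $C^\infty$-dense.
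\item (Action) We take $\iota_{X_H}\omega=-dH$. A contractible $m$-periodic orbit $x$ with capping disk $\bar x$ has action
\[
\cA(x)=\int_0^mH_t(x(t))\,dt-\int\bar x^*\omega.
\]
\item (Grading) The degree is the Conley--Zehnder index, normalized so that a critical point of Morse index $i$ of a $C^2$-small function has degree $i-2n$.
\item (Filtration) $CF(H^m)$ is the Floer complex of contractible orbits over a field, with differential $\partial$. The \textbf{level} $\ell(x)$ of a chain is the largest action occurring in it. The homology of the subcomplex of chains of level at most $\lambda$ is $HF^{\leq\lambda}(H^m)$.
\end{itemize}
By \cite{pss}, $HF_j(H^m)\cong H_{j+2n}(M)$. Thus
\begin{equation}\label{vanish}
HF_0(H^m)\text{ is spanned by }[M],\qquad HF_j(H^m)=0\ \text{ for }j>0.
\end{equation}

\subsection{Spectral invariants}
The number $c(H^m)$ is the least level of a cycle representing $[M]$. It extends continuously to degenerate Hamiltonians. The \textbf{spectral norm} is $\gamma(\phi)=c(H)+c(\bar H)$.

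\begin{theorem}\label{known}
The following statements hold over every field.
\begin{enumerate}[label=(\alph*)]
\item (Schwarz \cite{sch}; see also \cite{ms}) We have $c(0)=0$, $|c(H^m)-c(G^m)|\leq m|H-G|$ and $c(H^{l+m})\leq c(H^l)+c(H^m)$. Adding a function $\kappa(t)$ to $H$ adds $m\int_0^1\kappa$ to $c(H^m)$.
\item (Schwarz \cite{sch}) $\gamma$ is a well-defined nondegenerate norm on $\Ham(M,\omega)$, and $\gamma\leq\|\cdot\|$.
\item (Kislev and Shelukhin \cite{ks}) Let $H$ be strongly nondegenerate. Every boundary of level at most $\lambda$ in $CF(H^m)$ has a primitive of level at most $\lambda+\gamma(\phi^m)$. Moreover, multiplication by the fundamental classes of $\bar H^k$ and $H^k$ gives graded maps
\[
HF^{\leq\lambda}(H^{k+r})\longrightarrow HF^{\leq\lambda+c(\bar H^k)}(H^r)\longrightarrow HF^{\leq\lambda+\gamma(\phi^k)}(H^{k+r}).
\]
They are natural in $\lambda$, and their composition is induced by inclusion.
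\item (Buhovsky, Humili\`ere and Seyfaddini \cite{bhs}) For each $\epsilon>0$ there is a $C^0$-neighborhood of the identity on which $\gamma\leq\epsilon$.
\end{enumerate}
\end{theorem}

The neighborhood constructed in the proof of (d) does not depend on the field. That proof uses only the action spectrum and those properties of spectral invariants that are common to all fields. So (d) holds for $\gamma_*$ too.

\begin{lemma}\label{largep}
For each $\phi$, we have $\gamma_p(\phi)\to\gamma_\QQ(\phi)$ as $p\to\infty$.
\end{lemma}

\begin{proof}
For nondegenerate $H$, the Floer complex is a finite filtered complex over $\ZZ$. By \eqref{vanish}, $c(H)$ is the least $\lambda$ for which $HF_0^{\leq\lambda}(H)\to HF_0(H)$ is nonzero. This is determined by the ranks of finitely many integer matrices, and these ranks are the same over $\QQ$ and over $\FF_p$ for large $p$. The general case follows because the Lipschitz bound in Theorem \ref{known}(a) is uniform in the field.
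\end{proof}

\subsection{Floer equations in families}\label{families}
Let $\Sigma$ be a Riemann surface with cylindrical ends. We call the negative ends \textbf{inputs} and the positive ends \textbf{outputs}. Let $K$ be a Hamiltonian connection, that is, a $1$-form on $\Sigma$ with values in $C^\infty(M)$, equal to $H_t\,dt$ on each end. A finite energy solution of $(du-X_K)^{0,1}=0$ satisfies
\begin{equation}\label{energy}
\sum_{\text{outputs}}\cA\ \leq\ \sum_{\text{inputs}}\cA+\int_\Sigma\max_M|R_K|,
\end{equation}
where $R_K$ is the curvature; all of our surfaces have genus zero. Our connections have the form $K=\chi\,\tau^*(H_t\,dt)$, with $\chi$ real-valued and $\tau$ circle-valued. For these, $R_K=d\chi\wedge\tau^*(H_t\,dt)$.

We count solutions in finite-dimensional families, using the standard transversality, compactness, gluing and orientation theorems \cite{hut,ms,seibook}. No spheres bubble off, since $M$ is aspherical. The group $\ZZ/p$ will act freely on the parameter space, so generic perturbations can be chosen equivariantly. We take them so small that their effect on \eqref{energy} can be ignored, which is possible because only finitely many action values are involved.

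\section{$\ZZ/p$-equivariant Floer homology}

In Sections 3 and 4, $p$ is an odd prime, the coefficient field is $\FF_p$, and $H$ is strongly nondegenerate.

\subsection{Definition}
We recall the Borel construction of \cite{sei,sz}. Let $N=np$, and let $S\subset\CC^{N+1}$ be the unit sphere. The generator $\sigma$ of $\Gamma=\ZZ/p$ acts on $S$ by multiplication by $e^{2\pi i/p}$, and on $\RR/p\ZZ$ by $t\mapsto t+1$.

On $L=S/\Gamma$, choose a Morse--Smale function with exactly one critical point $q_l$ of each index $l=0,\dots,2N+1$. Let $W_l\subset S$ be the $l$-dimensional manifold of points whose upward gradient line converges to a lift of $q_l$. The standard choice has
\begin{equation}\label{skeleton}
W_l\subset S^{2m+1}=S\cap\CC^{m+1}\qquad\text{for }l\leq2m+1.
\end{equation}
The Morse cochain complex $C^*(L;\FF_p)$ has a basis $\varepsilon_0,\dots,\varepsilon_{2N+1}$ and zero differential.

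Choose generic compatible almost complex structures $J_{z,t}$, for $z\in S$ and $t\in\RR/p\ZZ$, with $J_{\sigma z,t+1}=J_{z,t}$. Near one chosen lift of each $q_l$, we require them to equal the family that defines $CF(H^p)$.

\begin{definition}
The \textbf{equivariant Floer complex} is
\[
CF^\Gamma(H^p)=\bigoplus_{i=0}^{2N+1}CF(H^p)\,\varepsilon_i,\qquad\deg\varepsilon_i=-i,\qquad D(x\,\varepsilon_i)=\sum_{l\geq i}\partial_{l,i}(x)\,\varepsilon_l.
\]
Here $\partial_{l,i}$ counts, modulo translation and $\Gamma$, pairs $(w,u)$ in which $w$ is an upward gradient line from a lift of $q_i$ to a lift of $q_l$, and $u$ is a Floer cylinder of $H^p$ for $J_{w(s),t}$.
\end{definition}

We have $D^2=0$ and $\partial_{i,i}=\pm\partial$. None of the maps $\partial_{l,i}$ raises the level. A chain of degree $0$ has the form $x=\sum x_i\varepsilon_i$ with $x_i\in CF_i(H^p)$. It is a cycle if and only if
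\begin{equation}\label{cycle}
\sum_{i\leq l}\partial_{l,i}\,x_i=0
\end{equation}
for all $l$. We call such a cycle \textbf{fundamental} if $x_0$ represents $[M]$.

\subsection{Properties}
Regard the plane as $\RR\times\RR/p\ZZ$ with a point added at $s=-\infty$. Fix a nondecreasing function $\chi_0(s)$ which vanishes for $s\leq-1/2$ and equals $1$ for $s\geq-1/4$. Equip the plane with the $\Gamma$-invariant connection
\begin{equation}\label{cap}
K_0=\chi_0(s)\,H_t\,dt.
\end{equation}
Let $e_l$ count pairs $(z,u)$, modulo $\Gamma$, where $z\in W_l$ and $u$ solves the Floer equation on this plane. On the output end we use $J_{w(s),t}$, where $w$ is the gradient line with $w(0)=z$. The ends of the one-dimensional moduli spaces give \eqref{cycle}, and $e_0$ is the cycle of \cite{pss} representing $[M]$. So $e=\sum e_l\varepsilon_l$ is a fundamental cycle.

\begin{lemma}\label{extend}
\leavevmode
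\begin{enumerate}[label=(\alph*)]
\item Every fundamental cycle is homologous to $e$.
\item Let $j\geq1$. Suppose that chains $x_i\in CF_i(H^p)$, $0\leq i\leq j$, satisfy \eqref{cycle} for $l\leq j$, and that $x_0$ represents $[M]$. Then they are the first components of a fundamental cycle.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Suppose that the first nonzero component of $x-e$ is the $i$-th. It is a $\partial$-cycle of degree $i$. It is a boundary, by assumption if $i=0$ and by \eqref{vanish} otherwise. So we can remove it by subtracting some $D(y\,\varepsilon_i)$. Continue by induction.

(b) Let $x=\sum_{i\leq j}x_i\varepsilon_i$. Since $D^2=0$, the $\varepsilon_{j+1}$-component of $Dx$ is a $\partial$-cycle. Its degree is $j\geq1$, so it is a boundary by \eqref{vanish}. Hence \eqref{cycle} for $l=j+1$ can be solved for $x_{j+1}$. Continue by induction.
\end{proof}

\section{Cyclic capacities}

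\subsection{Definition and increments}
We keep the auxiliary data of Section 3 fixed.

\begin{definition}
For $0\leq j\leq2N+1$, the \textbf{$j$-th cyclic capacity} is
\[
c_j(H;p)=\min\Big\{\max_{i\leq j}\ell(x_i)\ \Big|\ x\text{ is a fundamental cycle}\Big\}.
\]
\end{definition}

These numbers are nondecreasing in $j$. By adding boundaries $D(y\,\varepsilon_0)$ to $e$, we can make $x_0$ any cycle representing $[M]$. Hence $c_0(H;p)=c(H^p)$.

\begin{proposition}\label{step}
Let $j\leq2N$, $\lambda\geq c_j(H;p)$ and $\delta\geq0$. Suppose that every boundary of level at most $\lambda$ in $CF_j(H^p)$ has a primitive of level at most $\lambda+\delta$. Then $c_{j+1}(H;p)\leq\lambda+\delta$.
\end{proposition}

\begin{proof}
Take a fundamental cycle with $\ell(x_i)\leq\lambda$ for $i\leq j$. By \eqref{cycle}, the boundary $\partial x_{j+1}$ has level at most $\lambda$. Replace $x_{j+1}$ by a primitive of this boundary of level at most $\lambda+\delta$, and apply Lemma \ref{extend}(b).
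\end{proof}

\subsection{The lower bound}

\begin{proposition}\label{lower}
$c_{2n(p-1)}(H;p)\geq p\,c(H)$.
\end{proposition}

\begin{proof}
A cycle representing $[M]$ in $CF_0(H)$ is not the sum of a boundary and a chain of level less than $c(H)$. So there is a linear map $f:CF_0(H)\to\FF_p$ that vanishes on boundaries and on chains of level less than $c(H)$, and takes the value $1$ on $[M]$. Extend $f$ by zero to the other degrees.

Let $\pi:\Sigma\to\RR\times\RR/\ZZ$ be the $p$-fold cyclic cover, branched at one point, which is connected over the input end and trivial over the output end. Thus $\Sigma$ is a sphere with one input of period $p$ and $p$ outputs of period $1$. The deck group $\Gamma$ rotates the input and permutes the outputs cyclically. Give $\Sigma$ the flat invariant connection $\pi^*(H_t\,dt)$. Counting solutions coupled to parametrized gradient lines in $S$ gives the equivariant coproduct
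\[
CF^\Gamma(H^p)\longrightarrow C^*\big(L;CF(H)^{\otimes p}\big),
\]
where the coefficients on the right are twisted by the cyclic permutation. Composing with $f^{\otimes p}$, we obtain a chain map
\[
\Psi:CF^\Gamma(H^p)\longrightarrow C^*(L;\FF_p).
\]
The chain $\Psi(x\,\varepsilon_i)$ involves only $\varepsilon_l$ with $l\geq i$. By \eqref{energy} and the choice of $f$, it vanishes if $\ell(x)<p\,c(H)$.

We compute $\Psi(e)$. Homotopic chain maps induce the same map on the equivariant homology of $p$-th tensor powers \cite{sei,sz}. So for this computation we may replace $f$ by a cohomologous cocycle. By \eqref{vanish}, we may use the cocycle that counts planes with one input and a marked point mapping to a given point of $M$. Glue $p$ such planes, and the plane defining $e$, to $\Sigma$. We find that $\Psi(e)$ counts solutions on a sphere, parametrized by $L$, with $p$ point constraints that are permuted by $\Gamma$.

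Deform the connection equivariantly to zero and the almost complex structures to a fixed one. All solutions are then constant, and they are regular. Let the $p$ constraint points vary generically and equivariantly with $z\in S$, inside a chart $\CC^n\subset M$. A solution exists exactly when all $p$ points coincide. Therefore $\Psi(e)$ is, up to sign, the Euler class of the bundle
\[
S\times_\Gamma\big((\CC^n)^p/\text{diagonal}\big)\longrightarrow L.
\]
Each nontrivial character of $\Gamma$ occurs $n$ times in the fiber. So this class is $((p-1)!)^n\,v^{n(p-1)}$, where $v$ generates $H^2(L;\FF_p)$. It is a nonzero multiple of $\varepsilon_{2n(p-1)}$.

By Lemma \ref{extend}(a), $\Psi(x)=\Psi(e)$ for every fundamental cycle $x$. Hence some $x_i$ with $i\leq2n(p-1)$ has level at least $p\,c(H)$.
\end{proof}

\begin{corollary}\label{root}
For every $\phi\in\Ham(M,\omega)$ and every odd prime $p$, we have $\gamma_p(\phi)\leq4n\,\gamma_p(\phi^p)$.
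\end{corollary}

\begin{proof}
By continuity we may assume that $H$ is strongly nondegenerate. Theorem \ref{known}(c) and Propositions \ref{step} and \ref{lower} give
\[
p\,c(H)\leq c(H^p)+2n(p-1)\gamma_p(\phi^p).
\]
Add the same inequality for $\bar H$, and divide by $p$.
\end{proof}

\subsection{The upper bound}
The triangle inequality bounds $c(H^p)$ by about $\frac pb\,c(H^b)$. It does so by cutting the circle $\RR/p\ZZ$ into arcs of length $b$, which breaks the symmetry. We show that the cutting can be done equivariantly over $S^{2m+1}$ at the price of $O(m+1)$ defects. For $i\in\ZZ/p$, call the arc $[i,i+b]\subset\RR/p\ZZ$ the \textbf{$i$-th block}.

\begin{lemma}\label{tiling}
Let $b\geq1$ and $2m+3\leq p$. There are smooth functions $\theta_i:S^{2m+1}\to\RR$, indexed by $i\in\ZZ/p$, with $\theta_{i+1}(\sigma z)=\theta_i(z)$ and with the following properties.
\begin{enumerate}[label=(\alph*)]
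\item For each $z$, the blocks with $\theta_i(z)\geq1/2$ have embedded and pairwise disjoint interiors.
\item For each $z$, at least $p/b-8(m+1)$ indices $i$ satisfy $\theta_i(z)>1$.
\item The hypersurfaces $\{\theta_i=1\}$ are in general position with one another and with the manifolds $W_l$, $l\leq2m+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $z=(z_1,\dots,z_{m+1})\in S^{2m+1}$, put
\[
P_z(t)=\operatorname{Re}\sum_{l=1}^{m+1}\big(z_l\,e^{-2\pi\sqrt{-1}\,t/p}\big)^l.
\]
Then $P_{\sigma z}(t+1)=P_z(t)$. Since $P_z$ is a nonconstant trigonometric polynomial of degree at most $m+1$, it takes each value at most $2m+2$ times per period. List $P_z(1),\dots,P_z(p)$ in nonincreasing order. Let $A(z)$ be the first entry and $B(z)$ the entry in position $2m+3$, so that $A(z)>B(z)$. For $\nu\in\ZZ$, set
\[
\mu_\nu(z)=\frac{\max\{P_z(\nu)-B(z),\,0\}}{A(z)-B(z)}\in[0,1].
\]
These weights are continuous in $z$ and $p$-periodic in $\nu$. In each period, at most $2m+2$ of them are nonzero and at least one equals $1$.

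For $t\in\RR$, define
\[
F_\nu(t)=p^2\mu_\nu(z)-(t-\nu)^2,\qquad g_\nu(t)=F_\nu(t)-\max_{\nu'\neq\nu}F_{\nu'}(t),\qquad V_\nu=\{g_\nu\geq0\}.
\]
For $\nu'\neq\nu$, the function $F_\nu-F_{\nu'}$ is affine with slope at least $2$ in absolute value. Thus the sets $V_\nu$ are intervals that tile $\RR$ periodically. Moreover $g_\nu$ is concave, and $g_\nu(t)\geq2$ whenever $[t-1,t+1]\subset V_\nu$. If $\mu_\nu=0$, then $F_\nu\leq0$, whereas $\max_{\nu'}F_{\nu'}\geq3p^2/4$. Hence at most $2m+2$ of the intervals in each period are nonempty.

Now put
\[
\tilde\theta_i(z)=\max_{\nu\equiv i\ (\mathrm{mod}\ b)}\ \min\{g_\nu(i),\,g_\nu(i+b)\}.
\]
Only boundedly many indices compete in each of the maxima above, so $\tilde\theta_i$ is continuous. It is $p$-periodic in $i$, and $\tilde\theta_{i+1}(\sigma z)=\tilde\theta_i(z)$.

If $\tilde\theta_i>0$, then $[i,i+b]$ lies in the interior of some $V_\nu$ with $\nu\equiv i$ modulo $b$. Distinct intervals of this kind have disjoint interiors in $\RR$. If $V_\nu$ has length $d$, it contains at least $(d-2)/b-2\geq d/b-4$ of them with $\tilde\theta_i\geq2$. Summing over one period, we find at least $p/b-8(m+1)$ indices with $\tilde\theta_i\geq2$.

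Finally, let $\theta_0$ be a generic smooth function with $|\theta_0-\tilde\theta_0|<1/4$, and put $\theta_i(z)=\theta_0(\sigma^{-i}z)$. Then (a) and (b) hold. Property (c) follows from multijet transversality, because the points $\sigma^{-i}z$ are distinct.
\end{proof}

\begin{proposition}\label{upper}
For each $b\geq1$ there is a constant $C_b$, depending only on $b$, such that
\[
c_j(H;p)\leq\frac pb\,c(H^b)+C_b\,(j+1)\,|H|\qquad\text{for }0\leq j\leq p-3.
\]
\end{proposition}

\begin{proof}
Choose $m$ with $2m+1\in\{j,j+1\}$, and take the functions $\theta_i$ of Lemma \ref{tiling}. We modify the definition of $e$ by feeding an optimal cycle for $H^b$ into each block with $\theta_i>1$.

\smallskip
\emph{Step 1: one block.} Consider the rectangle $R=[-1,0]\times[0,b]$ and its interior point $o=(-3/4,b/2)$. Regard a punctured neighborhood of $o$ as an input end, with coordinates $(s',t')\mapsto o+e^{2\pi(s'+\sqrt{-1}\,t')/b}$. Choose a map $\tau:R\setminus\{o\}\to\RR/b\ZZ$ such that
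\begin{itemize}
\item $\tau=t$ for $s\geq-1/2$, and $\tau=t'$ near $o$;
\item $\tau$ is within $1/4$ of $0$ near the left, top and bottom sides.
\end{itemize}
This is possible because the prescribed values have degree one both along $\partial R$ and around $o$.

Define connections $K_\theta=\chi_\theta\,\tau^*(H_t\,dt)$ on $R$ as follows. For $\theta\leq1/2$, take $\chi_\theta=\chi_0(s)$, so that $K_\theta$ is the connection \eqref{cap}. As $\theta$ increases, deform $\chi_\theta$ through functions that vanish near $o$ and equal $1$ near the right side. For $\theta$ slightly less than $1$, let $\chi_\theta$ equal $\chi_0(s'+(1-\theta)^{-1})$ on the end and $1$ elsewhere. For $\theta\geq1$, take $\chi_\theta=1$ and make $o$ an input.

All these connections agree with \eqref{cap} near $\partial R$. They are flat for $\theta\geq1$. Their curvature integrals are at most $|H|$ times a constant depending only on $b$. As $\theta$ increases to $1$, a standard plane for $H^b$ breaks off at $o$.

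Fix regular data on this plane and on the end at $o$. Let $y_0\in CF_0(H^b)$ be the cycle defined by the plane. It represents $[M]$, and $\ell(y_0)\leq b|H|$. Let $y$ be a cycle representing $[M]$ with $\ell(y)=c(H^b)$. Since $\gamma_p(\phi^b)\leq2b|H|$, Theorem \ref{known}(c) gives $h\in CF_1(H^b)$ with
\[
\partial h=y-y_0,\qquad\ell(h)\leq3b|H|.
\]

\smallskip
\emph{Step 2: the family.} Let $z\in S^{2m+1}$. Start from the plane with the connection \eqref{cap}. For each $i$ with $\theta_i(z)\geq1/2$, replace the connection on $[-1,0]\times[i,i+b]$ by the translate of $K_{\theta_i(z)}$. By Lemma \ref{tiling}(a), these changes have disjoint supports. Since $H$ is $1$-periodic, we get a $\Gamma$-equivariant family of surfaces with connections. The surface over $z$ has one output of period $p$, and one input of period $b$ for each $i$ with $\theta_i(z)\geq1$.

Choose the almost complex structures equivariantly. On the output end use $J_{w(s),t}$ as before. Near the inputs, and near the planes that are about to break off, use the data fixed in Step 1. Perturb generically on the band $0\leq s\leq1$, depending smoothly and equivariantly on $z$.

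For disjoint subsets $I_0,I_1\subset\ZZ/p$, let $W_l(I_0,I_1)$ be the set of $z\in W_l$ such that
\[
\theta_i(z)=1\ \text{ for }i\in I_0,\qquad\theta_i(z)>1\ \text{ for }i\in I_1,\qquad\theta_i(z)<1\ \text{ otherwise}.
\]
For $l\leq2m+1$, this is a manifold of dimension $l-|I_0|$, by \eqref{skeleton} and Lemma \ref{tiling}(c). Define $x_l\in CF(H^p)$ by counting, modulo $\Gamma$, rigid pairs $(z,u)$ with $z$ in one of these manifolds and $u$ a solution on the surface over $z$. In this count we insert the chain $h$ at the inputs in $I_0$, and the chain $y$ at the inputs in $I_1$. We co-orient $W_l(I_0,I_1)$ in $W_l$ by the forms $d\theta_i$, $i\in I_0$. Both $d\theta_i$ and $h$ have odd degree, so the count does not depend on an ordering of $I_0$. The degree of $x_l$ is $(l-|I_0|)+|I_0|=l$.

\smallskip
\emph{Step 3: the cycle equations.} Consider the one-dimensional moduli spaces of the same kind, weighted by the same inputs. Their ends are of the following types.
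\begin{enumerate}[label=(\roman*)]
\item The solution, possibly together with the gradient line, breaks at the output. These ends contribute $\sum_{i\leq l}\partial_{l,i}x_i$.
\item A cylinder breaks off at an input in $I_1$. These contribute zero, since $\partial y=0$.
\item Some $\theta_i(z)$ increases to $1$, and a plane breaks off. By gluing, this gives the count over the wall $\theta_i=1$ with $y_0$ inserted at the $i$-th input.
\item Some $\theta_i(z)$ decreases to $1$. This gives the same count with $y$ inserted and with the opposite orientation.
\item A cylinder breaks off at an input $i\in I_0$. This gives the same count with $\partial h$ inserted.
\end{enumerate}
Since $\partial h=y-y_0$, the contributions (iii)--(v) cancel, once the sign in the co-orientation convention for a wall is chosen accordingly. So \eqref{cycle} holds for $l\leq2m+1$.

The finite set $W_0$ misses the walls. Hence $x_0$ is a product of cycles representing the unit $[M]$, and it represents $[M]$. By Lemma \ref{extend}(b), the chains $x_0,\dots,x_{2m+1}$ extend to a fundamental cycle.

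\smallskip
\emph{Step 4: the level.} For every $z$, Lemma \ref{tiling} gives
\[
p/b-8(m+1)\leq|I_1|\leq p/b.
\]
The connection is flat over the blocks in $I_1$. The rest of the circle has length at most $8b(m+1)$, so it contains at most $8(m+1)$ other modified blocks. Therefore $|I_0|\leq8(m+1)$, and the curvature integral is at most $C'_b(m+1)|H|$ for a constant $C'_b$ depending only on $b$. By \eqref{energy}, every orbit occurring in $x_l$ has action at most
\[
|I_1|\,c(H^b)+3b\,|I_0|\,|H|+C'_b(m+1)|H|\ \leq\ \frac pb\,c(H^b)+(32b+C'_b)(m+1)|H|.
\]
Here we used $|c(H^b)|\leq b|H|$. Since $m\leq j$, the proposition follows.
\end{proof}

\section{Non-recurrence}

We use one consequence of the prime number theorem: the least prime greater than $T$ is $T+o(T)$ as $T\to\infty$.

\subsection{Autonomous flows}\label{flowsec}

\begin{proof}[Proof of Theorem \ref{flows}]
Fix $s>0$, and let $p$ be the least prime greater than $t/s$. As $t\to\infty$, we have $p\to\infty$ and $t/p\to s$. By Corollary \ref{root},
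\[
4n\,\gamma_*(\phi^t)\geq\gamma_p(\phi^{t/p})\geq\gamma_p(\phi^s)-\|\phi^{s-t/p}\|.
\]
The right side tends to $\gamma_\QQ(\phi^s)$ by Lemma \ref{largep}. This proves the inequality.

If the flow is nontrivial, it follows that $\phi^t\neq\id$ for all $t>0$. The maps $\phi^t$ are then separated from the identity on compact subintervals of $[1,\infty)$ by continuity. For large $t$ they are separated from it by the inequality and Theorem \ref{known}(b),(d).
\end{proof}

\subsection{Comparison with a nearby prime}\label{nearby}

\noindent\textbf{Notation.} Let $H$ generate $\phi$. Let $p$ be an odd prime, and let $a,k,r$ be positive integers with
\[
ap=k+r.
\]
The coefficient field is $\FF_p$. We say that $H$ is \textbf{normalized} if $c(H^k)=0$. This can be arranged by adding to $H$ a fixed bump function of $t$ with integral $1$, multiplied by the number $-c(H^k)/k$. That number has absolute value at most $|H|$, so normalizing changes the $C^2$-norm of $H$ by at most a bounded factor.

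Let $G$ be a Hamiltonian obtained from $H^a$ by a fixed reparametrization of time. Then $G^m$ and $H^{am}$ have the same filtered Floer homology. When $H$ is strongly nondegenerate, we abbreviate $c_j(G;p)$ to $\lambda_j$.

\begin{lemma}\label{transfer}
Let $H$ be strongly nondegenerate and normalized, and let $j\leq2N$. Suppose that no generator of $CF_{j+1}(H^r)$ has action greater than $E$. Then
\[
\lambda_{j+1}\leq\max\{\lambda_j,E\}+\gamma_p(\phi^k).
\]
\end{lemma}

\begin{proof}
Put $\lambda=\max\{\lambda_j,E\}$ and $\delta=\gamma_p(\phi^k)$. By the normalization, $\delta=c(\bar H^k)$. Consider a class in $HF_j^{\leq\lambda}(H^{k+r})$ which dies in $HF_j(H^{k+r})$. The first map of Theorem \ref{known}(c) sends it to a class in $HF_j^{\leq\lambda+\delta}(H^r)$ which dies in $HF_j(H^r)$. This class is already zero, because all chains in $CF_{j+1}(H^r)$ have level at most $\lambda$. Applying the second map, we see that the original class dies at level $\lambda+\delta$. Now use Proposition \ref{step}.
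\end{proof}

The assumption on the type of $M$ enters only through the next lemma.

\begin{lemma}\label{linear}
Let $M$ be of nonpositive type and let $H$ be strongly nondegenerate. There is a constant $C_1\geq1$, depending only on $M$ and on a $C^2$-bound for $H$, with the following property. For every $r\geq1$, each generator of $CF(H^r)$ has action at most $C_1r$ or degree at most $C_1r$.
\end{lemma}

\begin{proof}
Let $\rho$ be the first Chern form of a Hermitian connection on $TM$. Let $x$ be a contractible $r$-periodic orbit. Parallel transport along $x$, closed up by a path of bounded length in $U(n)$, gives a unitary frame along $x$. In this frame the linearized flow is generated by matrices of bounded norm, so its Conley--Zehnder index is $O(r)$. By Chern--Weil theory, the first Chern number of $\bar x^*TM$ relative to the frame is $\int\bar x^*\rho+O(1)$. Therefore
\[
\deg x=-2\int\bar x^*\rho+O(r),\qquad\cA(x)=-\int\bar x^*\omega+O(r).
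\]
The form $\alpha\omega+\beta\rho$ has a bounded primitive on the universal cover, and $x$ has length $O(r)$. By Stokes' theorem,
\[
\alpha\,\cA(x)+\tfrac\beta2\deg x=O(r).
\]
Since $\alpha$ and $\beta$ are nonnegative and not both zero, the lemma follows.
\end{proof}

\begin{proposition}\label{compare}
Let $M$ be of nonpositive type, let $\phi\in\Ham(M,\omega)$, and let $a,b\geq1$. There is a constant $C$ such that, whenever $ap=k+r$ and $Cr\leq p$,
\[
\gamma_p(\phi^a)\leq\Big(4n+\frac ak\Big)\gamma_p(\phi^k)+\frac2b\,\gamma_p(\phi^{ab})+\frac{Cr}p.
\]
\end{proposition}

\begin{proof}
All constants below depend only on $M$, $a$, $b$ and a $C^2$-bound for $H$. Both sides of the inequality are continuous in $H$, so we may assume that $H$ is strongly nondegenerate. Normalize $H$. Let $C_1$ be as in Lemma \ref{linear}, and put $j_0=\lceil C_1r\rceil$. If $C$ is large enough, the condition $Cr\leq p$ implies $j_0\leq p-3$, $k\geq ap/2$ and $p\geq4b$.

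By Lemmas \ref{transfer} and \ref{linear}, for $j\geq j_0$ we have
\[
\lambda_{j+1}\leq\max\{\lambda_j,C_1r\}+\gamma_p(\phi^k).
\]
Iterating this and using Proposition \ref{lower}, we get
\begin{equation}\label{chain}
p\,c(H^a)\leq\lambda_{2n(p-1)}\leq\max\{\lambda_{j_0},C_1r\}+2np\,\gamma_p(\phi^k).
\end{equation}
Proposition \ref{upper}, applied to $G$, gives
\begin{equation}\label{start}
\lambda_{j_0}\leq\frac pb\,c(H^{ab})+C_2r.
\end{equation}
To estimate $c(H^{ab})$, let $q=\lfloor k/(ab)\rfloor$, so that $q\geq p/(4b)$. By the normalization and Theorem \ref{known}(a),
\[
0\leq\gamma_p(\phi^k)=c(\bar H^k)\leq q\,c(\bar H^{ab})+ab|H|.
\]
It follows that
\begin{equation}\label{drift}
\frac pb\,c(H^{ab})=\frac pb\big(\gamma_p(\phi^{ab})-c(\bar H^{ab})\big)\leq\frac pb\,\gamma_p(\phi^{ab})+4ab|H|.
\end{equation}
Combining \eqref{chain}, \eqref{start} and \eqref{drift} and dividing by $p$, we obtain
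\[
c(H^a)-\frac ak\,c(H^k)\leq2n\,\gamma_p(\phi^k)+\frac1b\,\gamma_p(\phi^{ab})+\frac{C_3r}p.
\]
The left side does not change when a function of $t$ is added to $H$. So the inequality holds without the normalization. Adding the same inequality for $\bar H$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Lambda=\liminf\gamma_*(\phi^k)$. We may assume that $\Lambda<\infty$. Fix $a\geq1$, and fix $b$ with $\gamma_*(\phi^b)\leq\Lambda+1$. Then $\gamma_p(\phi^{ab})\leq a(\Lambda+1)$ for all odd primes $p$.

Let $k\to\infty$ along a sequence with $\gamma_*(\phi^k)\to\Lambda$. Let $p$ be the least prime greater than $k/a$, and put $r=ap-k\geq1$. Then $p\to\infty$ and $r/p\to0$. Proposition \ref{compare} and Lemma \ref{largep} give
\[
\gamma_\QQ(\phi^a)\leq4n\Lambda+\frac{2a(\Lambda+1)}b.
\]
Since $b$ can be taken arbitrarily large, $\gamma_\QQ(\phi^a)\leq4n\Lambda$.
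\end{proof}

\subsection{Arbitrary aspherical manifolds}\label{gensec}
When $r=1$, no assumption on the type is needed.

\begin{lemma}\label{one}
For every $\phi\in\Ham(M,\omega)$ there is a constant $C$ such that, whenever $ap=k+1$ with $p$ an odd prime,
\[
\gamma_p(\phi^a)\leq(4n+1)\,\gamma_p(\phi^k)+\frac Cp.
\]
\end{lemma}

\begin{proof}
As before, we may take $H$ strongly nondegenerate and normalized. Contractible loops of bounded length bound disks of bounded area. So all generators of $CF(H)$ have action at most a constant $E$, which depends only on $M$ and on a $C^1$-bound for $H$. In particular,
\[
\lambda_0=c(H^{k+1})\leq c(H^k)+c(H)\leq E.
\]
Lemma \ref{transfer} applies for every $j$. Together with Proposition \ref{lower}, it gives
\[
c(H^a)-\frac ak\,c(H^k)\leq2n\,\gamma_p(\phi^k)+\frac Ep.
\]
Add the same inequality for $\bar H$, and note that $a\leq k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{divis}]
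Fix a term $k\geq2$ of the sequence. Let $p$ be the least prime greater than $k$, and put $r=p-k$. Suppose that infinitely many $k_i$ are not divisible by $p$. For each of them, choose $1\leq m_i<p$ and $a_i\geq1$ with $a_ip=m_ik_i+1$. Put $\psi_i=\phi^{a_i}$ and $\eta_i=\phi^{m_ik_i}$. Then
\[
\psi_i^p=\phi\,\eta_i,\qquad\gamma_p(\eta_i)\leq p\,\gamma_*(\phi^{k_i})\longrightarrow0.
\]
By Lemma \ref{one}, $\gamma_p(\psi_i)\leq C/p+o(1)$ as $i\to\infty$. Apply Corollary \ref{root} to $\psi_i^k$, whose $p$-th power is $\phi^k\eta_i^k$. This gives
\[
\gamma_p(\psi_i^k)\leq4n\,\gamma_*(\phi^k)+o(1).
\]
Since $\phi=\psi_i^k\,\psi_i^r\,\eta_i^{-1}$, letting $i\to\infty$ yields
\[
\gamma_p(\phi)\leq4n\,\gamma_*(\phi^k)+\frac{Cr}p.
\]
As $k$ runs through the sequence, the right side tends to $0$. By Lemma \ref{largep}, the left side tends to $\gamma_\QQ(\phi)>0$. So for every sufficiently large term $k$, the least prime greater than $k$ divides all but finitely many of the $k_i$.
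\end{proof}

\end{document}
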